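# Polylogarithmic torsion bounds for the stable stems, and an effective nilpotence theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $p$-primary part of the $n$-th stable stem is killed by $p^k$ with $k=(\frac12+o(1))(\log_p n)^2$. The best previous bound was $k=o(n)$, and the image of $J$ shows that $k$ must sometimes be as large as $\log_p n$. We deduce an explicit sublinear vanishing curve for the Adams–Novikov spectral sequence, and a form of the nilpotence theorem with exponent $n^{O(\log n)}$.

## 1. Introduction

Nakai and Ravenel [NR] compute stable homotopy groups in a range by descending towards the sphere from the spectra $T(m)$, which satisfy $BP_*T(m)=BP_*[t_1,\dots,t_m]$. We compare the sphere with $T(m)$ for $m\approx\log_p n$ in order to address two questions about all stems. How large can the order of an element be? How quickly is it nilpotent?

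Spectra are $p$-local except in Corollary D, and $S$ is the $p$-local sphere. Let $I$ be the fibre of $S\to BP$, and write $I^s=I^{\otimes s}$. The Adams–Novikov filtration is
$$F^s\pi_nY=\operatorname{im}\big(\pi_n(I^s\otimes Y)\to\pi_nY\big).$$
For $n\geq1$, let $e_p(n)$ be the least $k$ with $p^k\pi_nS=0$. Let $g_p(n)$ be the largest $s$ such that $F^s\pi_jS\ne0$ for some $j\le n$.

### Previous results

The vanishing lines of Adams and Liulevicius give $e_p(n)\le n/(2p-2)+O(1)$. The linear coefficient was lowered by Davis–Mahowald, González and Burklund; see [Bu, §1] for the history. To our knowledge the best bound is Burklund's theorem [Bu] that $e_p(n)=o(n)$, with no explicit rate. The image of $J$ gives $e_p(n)\ge\log_pn-O(1)$ for infinitely many $n$.

Burklund proves $e_p(n)=O(g_p(n)+\log n)$ and then uses $g_p(n)=o(n)$. The latter is a form of the Devinatz–Hopkins–Smith nilpotence theorem [DHS], due to Hopkins and Smith (see [Ho, Ma2]). Hopkins and Smith conjectured that $g_p(n)=n^{1/2+o(1)}$. By this route, even their conjecture would give only $e_p(n)\le n^{1/2+o(1)}$.

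### New results

For $m\ge1$ put
$$c(m)=\binom{m+1}{2}+m\lfloor\log_p3m\rfloor,\qquad k(m)=c(m)+3m .$$

**Theorem A.** *Let $n\ge p-1$ and $m=\lfloor\log_p(n+1)\rfloor$. Then $e_p(n)\le k(m)+4m$. In particular,*
$$e_p(n)\le\big(\tfrac12+o(1)\big)(\log_pn)^2 .$$

(For $0<n<p-1$ the group $\pi_nS$ is zero.) Theorem A follows from a statement about all connective spectra.

**Theorem B.** *Let $Y$ be connective and $m\ge1$. If $0\le n<(p^{m+1}-1)(s-2m)$, then $p^{k(m)}\cdot F^s\pi_nY=0$.*

Theorem B also yields a vanishing curve.

**Theorem C.** *Let $Y$ be connective, $n\geq0$ and $m\ge1$. If $s\ge n/p^m+p^{160m^2}$, then $F^s\pi_nY=0$. In particular,*
$$g_p(n)=O\big(n\cdot p^{-\sqrt{\log_pn}/13}\big).$$

**Corollary D.** *The following hold without localization.*

1. *The exponent of the $n$-th stable stem is at most $\exp(n^{1/3+o(1)})$.*
2. *There is an absolute constant $C$ with the following property. If $A$ is a connective ring spectrum and $x\in\pi_nA$ maps to zero in $MU_nA$, then $x^N=0$ for all $N\ge\exp(C\log^2(n+2))$. This applies to every element of a positive stable stem.*

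Mathew [Ma1, §1] observed that some universal exponent $N(n)$ exists in (2), by an argument that gives no bound. Our proofs do not use the nilpotence theorem, so they also reprove it for connective ring spectra.

We do not prove the Hopkins–Smith conjecture. The maximal order of growth of $e_p(n)$ remains undetermined between $\log n$ and $\log^2n$.

### Method

We map the synthetic sphere to a tower built from the Tate cohomology of a finite algebra of reduced powers. This tower detects all elements above a line of small slope, so it suffices to bound the order of its unit. In stem zero the tower has only $O(m)$ nonnegative filtrations. The de Rham complex of $BP_*T(m)$ controls filtration zero, and Adams operations control the others. For Theorem C we remove the resulting power of $p$, one factor at a time, using the $C_p$-norm.

Several ingredients come from elsewhere.

- The use of Adams operations to bound torsion on the $E_2$-page follows [Bu].
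- The Tate idempotent is of the kind studied by Rickard [Ri].
- Lemma 5.1 is a version of J. Smith's construction [R2, Appendix C], and Lemma 5.2 makes an argument of [HPS] quantitative.
- Comparing the norm with the tom Dieck splitting is the mechanism of the Kahn–Priddy theorem; see [Ba].
- Lowering $p$-adic valuations with $a\mapsto(a^p-a)/p$ is familiar from [MNN].

## 2. Synthetic spectra

Let $\mathcal T$ be the localizing subcategory of $p$-local $BP$-synthetic spectra [Ps] generated by the compact invertible objects $S^{s,t}=\Sigma^{-s}\nu S^t$. Its unit is $\mathbb 1=S^{0,0}$. Put $\pi^{s,t}Z=[S^{s,t},Z]$. The indexing is that of $\operatorname{Ext}^{s,t}$, and $t-s$ is the *stem*.

Call a spectrum *torsion-free* if it is bounded below and its $\mathbb Z_{(p)}$-homology is free of finite type. We use the following results of [Ps].

**(S1)** There is a class $\tau\in\pi^{-1,-1}\mathbb 1$ such that $\mathbb 1/\tau$ is a commutative algebra. Its category $\mathcal D$ of modules in $\mathcal T$ is, symmetric monoidally, the Ind-completion of the thick subcategory generated by the shifts of $BP_*$ in the derived category of $BP_*BP$-comodules.

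A bounded complex $M$ of comodules therefore defines an object of $\mathcal D$, and hence of $\mathcal T$, with $\pi^{s,t}M=\operatorname{Ext}^{s,t}(BP_*,M)$. This assignment respects short exact sequences and filtered colimits of comodules.

**(S2)** The functor $\nu$ preserves filtered colimits and those cofibre sequences that are short exact on $BP_*$. Also $\nu Y/\tau=BP_*Y$. In particular, if $Y$ is torsion-free, then $\nu Y$ lies in $\mathcal T$ and has one cell $S^{0,t}$ for each generator of $H_tY$.

**(S3)** The realization map $\pi^{s,t}\nu Y\to\pi_{t-s}Y$ is an isomorphism for $s\le0$. If $Y$ is a $BP$-module, then $\pi^{s,t}\nu Y=0$ for $s>0$.

Apply $\nu$ to the cofibre sequences $Z\to BP\otimes Z\to\Sigma I\otimes Z$ for $Z=\Sigma^aI^a\otimes Y$. By (S3), for $s\ge0$ the canonical map factors, up to sign, as
$$\pi_{t-s}(I^s\otimes Y)\twoheadrightarrow\pi^{s,t}\nu Y\to\pi_{t-s}Y. \tag{1}$$
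The spectrum $I$ is $1$-connective. So for torsion-free $Y$ the groups $\pi^{s,t}\nu Y$ are finitely generated, and in a fixed stem they vanish for large $s$. Moreover, $\pi^{*,*}\mathbb 1$ vanishes in negative stems and equals $\mathbb Z_{(p)}[\tau]$ in stem zero.

It follows in the usual way that $\mathcal T$ has a Postnikov $t$-structure by stems. Its heart is the category of graded $\mathbb Z_{(p)}[\tau]$-modules.

We also use the following standard fact (see [Ma2, §2]).

**(N)** Let $\iota:K\to\mathbb 1$ be a map. If $Z$ has a filtration with $j$ layers $Z_a$ such that each $\iota\otimes Z_a$ is null, then $\iota^{\otimes j}\otimes Z$ is null.

## 3. The Tate tower

Fix $m\ge1$ and put
$$d=p^{m+1},\qquad\beta=2m(d-1).$$
The *depth* of a bidegree $(s,t)$ is $t-ds$. Suspension raises stem by $1$ and depth by $d$.

Say that $Z$ *vanishes below depth $a$* if $\pi^{s,t}Z=0$ whenever $t-ds<a$. This property is closed under colimits and extensions. Hence, if $Z$ vanishes below depth $a$ and $Z'$ is built from cells of depth $\ge b$, then $Z\otimes Z'$ vanishes below depth $a+b$.

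Let $\mathfrak m=(p,v_1,v_2,\dots)$ and $P_*=BP_*BP/\mathfrak m=\mathbb F_p[t_1,t_2,\dots]$, where $|t_i|=2(p^i-1)$. Consider the quotient Hopf algebra
$$B_*=\mathbb F_p[t_1,\dots,t_m]/\big(t_1^{p^m},t_2^{p^{m-1}},\dots,t_m^p\big).$$
Let $P$ and $B$ be the duals of $P_*$ and $B_*$. We regard $B_*$-comodules as $B$-modules on which $B$ lowers degree. The free modules are the sums of shifts of $B_*$. We need three estimates.

**(B1)** The top degree of $B_*$ is $\sum_{i=1}^m2(p^i-1)(p^{m+1-i}-1)\le\beta$.

**(B2)** The algebra $Q=P_*\square_{B_*}\mathbb F_p$ has no elements in degrees strictly between $0$ and $d$. Indeed, its polynomial generators have degrees $2d(1-p^{-i})$ for $i\le m$ and $2(p^i-1)$ for $i>m$.

**(B3)** $\operatorname{Ext}^{j,t}_B(\mathbb F_p,\mathbb F_p)=0$ for $t>jd$. Indeed, the May spectral sequence [R1, §3.2] has generators $h_{i,a}$, with $i+a\le m$, in bidegree $(1,2p^a(p^i-1))$. For odd $p$ it also has generators $b_{i,a}$ in bidegree $(2,2p^{a+1}(p^i-1))$. All of these satisfy $t\le jd$.

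Let $\mathcal B$ be the Ind-completion of the bounded derived category of finite-dimensional graded $B_*$-comodules. Reduction modulo $\tau$, followed by derived reduction modulo $\mathfrak m$, gives a symmetric monoidal functor $i^*:\mathcal T\to\mathcal B$. It preserves colimits and compact objects.

Its right adjoint $i_*$ is therefore lax symmetric monoidal and preserves colimits. The projection formula $i_*M\otimes Z\simeq i_*(M\otimes i^*Z)$ holds, since it holds when $Z$ is a sphere. By change of rings [R1, A1.3.12], $i_*M$ is the comodule $P_*\square_{B_*}M$ when $M$ is a comodule.

Let $\cdots\to E_1\to E_0\to\mathbb F_p$ be the minimal free resolution over $B$. Let $E\in\mathcal B$ be the colimit of the complexes $E_j\to\cdots\to E_0$, and let $\widetilde E$ be the cofibre of $E\to\mathbb F_p$. The resolution becomes split exact after tensoring with $B_*$, so $\widetilde E\otimes B_*=0$. Hence $\widetilde E\otimes E=0$, and $\widetilde E$ is an idempotent algebra.

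Applying $i_*$ to $E\to\mathbb F_p\to\widetilde E$ gives a cofibre sequence
$$G\to R\to R'$$
in $\mathcal T$ whose second map is a ring map. Let $K$ and $K'$ be the fibres of the units of $R$ and $R'$.

**Lemma 3.1.**

1. *$K$ is built from cells of stem $\ge0$ and depth $\ge0$.*
2. *$G$ vanishes below depth $-\beta$.*
3. *$R'\otimes\nu T(m)=0$ and $R'\otimes G=0$.*

*Proof.* (1) The unit of $R$ is the composite $\mathbb 1\to\mathbb 1/\tau=BP_*\to\mathbb F_p\to Q$. The object $\mathbb F_p$ is obtained from $\mathbb 1$ by coning off $\tau,p,v_1,\dots$ in turn. Each step adds a copy of the preceding object tensored with $S^{-2,-1}$ or $S^{-1,|v_i|}$. By (B2), $Q/\mathbb F_p$ is filtered by objects $S^{0,t}\otimes\mathbb F_p$ with $t\ge d$. So the cofibre of the unit has cells of stem $\ge1$ and depth $\ge d$. Now desuspend.

(2) By (B3), $E_j$ is generated in degrees $\ge-jd$. By (B1), it is a sum of copies of $B_*$ shifted by internal degrees $t\ge-jd-\beta$. The homotopy of $i_*B_*$ is $\mathbb F_p$, in bidegree $(0,0)$. So the homotopy of $\Sigma^ji_*E_j$ lies in bidegrees $(-j,t)$ of depth $t+jd\ge-\beta$. These objects are the layers of $G$.

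(3) The comodules $i^*\nu T(m)=\mathbb F_p[t_1,\dots,t_m]$ and $i^*\nu BP=P_*$ are free over $B$, by the Milnor–Moore theorem. The projection formula gives $R'\otimes\nu T(m)=R'\otimes\nu BP=0$. Finally, $G$ is built from shifts of $i_*B_*=P_*\simeq\nu BP\otimes\mathbb F_p$. ∎

Form the two Adams towers and the fibre of the comparison map:
$$T_j=\operatorname{cofib}(K^{\otimes j}\to\mathbb 1),\qquad T'_j=\operatorname{cofib}(K'^{\otimes j}\to\mathbb 1),\qquad G_j=\operatorname{fib}(T_j\to T'_j).$$
The object $T'_j$ has layers $K'^{\otimes a}\otimes R'$ for $0\le a<j$. In particular,
$$T_j'\otimes\nu T(m)=0. \tag{2}$$

**Lemma 3.2.** *Every $G_j$ vanishes below depth $-\beta$. Moreover, $\pi^{2m,2m}T'_j=0$.*

*Proof.* The layers of $G_j$ are the fibres of $K^{\otimes a}\otimes R\to K'^{\otimes a}\otimes R'$. The cofibre of $K\to K'$ is $G$, so this map becomes an equivalence after tensoring with $R'$. The layers are therefore $K^{\otimes a}\otimes G$, and Lemma 3.1 gives the first claim.

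For the second, use the exact sequence
$$\pi^{2m,2m}T_j\to\pi^{2m,2m}T'_j\to\pi^{2m+1,2m}G_j .$$
Since $K^{\otimes j}$ has no homotopy in negative stems, the left group is a quotient of $\pi^{2m,2m}\mathbb 1=0$. The right group has depth $-\beta-d$, so it also vanishes. ∎

**Lemma 3.3.** *Let $Y$ be finite and torsion-free. A nonzero class $x\in\pi^{s,t}\nu Y$ has nonzero image in $\pi^{s,t}(T_j\otimes\nu Y)$ for some $j$.*

*Proof.* By (1), $x$ is nonzero in $\nu Y/\tau^a$ for large $a$. By finite generation, it is then nonzero in $\nu Y/(\tau^a,p^b)$ for large $b$. Let $Z$ be the truncation of this object to stems $\le t-s$. The homotopy of $Z$ lies in finitely many stems and is killed by a power of $(p,\tau)$. So $Z$ has a finite filtration whose layers $H$ each lie in a single stem and have homotopy killed by $(p,\tau)$.

Let $H$ be such a layer, in stem $n$. Then $K\otimes H$ is $n$-connective. Its homotopy in stem $n$ is generated by products of classes of $H$ with classes of $K$ in stem zero. The latter map into $(p,\tau)\subset\mathbb Z_{(p)}[\tau]$, because the unit of $R$ is nonzero. So $K\otimes H\to H$ is zero in stem $n$, and is therefore null.

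By (N), $Z\to T_j\otimes Z$ is split injective for large $j$. Since $x$ is nonzero in $Z$, the lemma follows. ∎

## 4. The order of the unit

### Adams operations

Let $\ell=3$ if $p=2$, and let $\ell$ be a primitive root modulo $p^2$ if $p$ is odd. Then $v_p(\ell^u-1)\le2+v_p(u)$ for $u\ge1$. Put $\epsilon(t)=\ell^{t/2}-1$ for even $t$, and $\epsilon(t)=1$ for odd $t$.

Even comodules are quasi-coherent sheaves on the moduli stack of formal groups over $\mathbb Z_{(p)}$. Multiplication by $\ell$ is a natural automorphism of every such formal group, and it acts by $\ell$ on the Lie algebra (compare [Bu, §2]). It, or its inverse, thus gives a natural automorphism $\psi$ of even comodules that acts by $\ell^u$ on the shift of $BP_*$ by $2u$.

Let $\theta$ be $\psi-1$ on even comodules and the identity on odd comodules. Applied termwise to complexes, $\theta$ gives a natural endomorphism of the identity functor of $\mathcal D$. It acts on $S^{s,t}/\tau$ by $\epsilon(t)$. By naturality,
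$$\theta_Z\circ y=\epsilon(t)\,y\qquad\text{for } Z\in\mathcal D,\ y\in\pi^{s,t}Z. \tag{3}$$
In particular $\epsilon(t)$ kills $\operatorname{Ext}^{s,t}(BP_*,BP_*)$, as in [Bu]. The Tate tower inherits this property.

**Lemma 4.1.** *The image of $\pi^{s,t}(T'_{2j}/\tau)\to\pi^{s,t}(T'_j/\tau)$ is killed by $\epsilon(t)$.*

*Proof.* Work in $\mathcal D$. Put $Z=T'_j/\tau$ and $J=K'^{\otimes j}/\tau$, and let $\iota:J\to\mathbb 1/\tau$ be the canonical map, with cofibre $Z$. Since $Z$ has $j$ layers that are modules over $R'/\tau$, fact (N) gives $\iota\otimes Z=0$.

As $\epsilon(0)=0$, the map $\theta_Z$ vanishes on $\mathbb 1/\tau\to Z$. So it factors as $Z\to\Sigma J\xrightarrow{g}Z$. The composite $T'_{2j}/\tau\to Z\to\Sigma J$ factors through $\iota\otimes1:J\otimes\Sigma J\to\Sigma J$, and
$$g\circ(\iota\otimes1)=(\iota\otimes Z)\circ(1\otimes g)=0 .$$
Thus $\theta_Z$ vanishes on $T'_{2j}/\tau\to Z$. Now apply (3). ∎

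### The de Rham complex

**Lemma 4.2.** *For every $j$, the group $\pi^{0,0}(T'_j/\tau)$ is killed by $p^{c(m)}$.*

*Proof.* Let $A=BP_*T(m)=BP_*[t_1,\dots,t_m]$, and let $\Omega=(\Omega^0\to\cdots\to\Omega^m)$ be its de Rham complex over $BP_*$. Since $A$ is a comodule algebra, $\Omega$ is a complex of comodules.

Filter each $\Omega^q$ by the internal degree of its $A$-basis elements $\mathrm dt_{i_1}\cdots\mathrm dt_{i_q}$. This is a finite filtration by subcomodules, and its layers are sums of shifts of $A=\nu T(m)/\tau$. By (2), $T'_j\otimes\Omega=0$.

Put $N=3md$. Let $\Omega_{\le N}$ be the $BP_*$-span of the monomial forms of internal degree at most $N$. This is a subcomplex of comodules, compact in $\mathcal D$, and it contains $BP_*$ as the constants.

*Step 1: $\pi^{0,0}(T'_j\otimes\Omega_{\le N})=0$.* Let $V=\Sigma^{-1}(\Omega/\Omega_{\le N})$, so that $T'_j\otimes\Omega_{\le N}\simeq T'_j\otimes V$. The object $V$ is built from objects $S^{s,t}/\tau$ with $s\le m+1$ and $t>N$. So its cells have positive stem, and depth greater than $N-(m+1)d\ge\beta-d$. Consider the exact sequence
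$$\pi^{0,0}(T_j\otimes V)\to\pi^{0,0}(T'_j\otimes V)\to\pi^{1,0}(G_j\otimes V).$$
The left group vanishes by connectivity. The right group has depth $-d$, so it vanishes by Lemma 3.2.

*Step 2: multiplication by $p^{c(m)}$ on $BP_*$ factors through $\Omega_{\le N}$ in $\mathcal D$.* Let $C=\Omega_{\le N}/BP_*$. As a complex of $BP_*$-modules, $C$ splits by multidegree:
$$C=BP_*\otimes\bigoplus_w C_w,\qquad C_w=\bigotimes_{i:\,w_i>0}\Big(\mathbb Z_{(p)}\xrightarrow{\,w_i\,}\mathbb Z_{(p)}\Big).$$
Here $w$ runs over the nonzero elements of $\mathbb N^m$ with $\sum w_i|t_i|\le N$. Each nonzero $w_i$ kills $H^*C_w$, and $H^0C_w=0$.

Suppose $H^qC_w\ne0$. Then at least $q$ of the $w_i$ are nonzero, so for some $i\ge q$ we have
$$0<w_i\le N/|t_i|\le N/p^q .$$
Hence $H^qC$ is killed by $p^{a_q}$, where $a_q=m+1-q+\lfloor\log_p3m\rfloor$. We have $\sum_{q=1}^ma_q=c(m)$.

Filtering $C$ by its cohomology shows that $p^{c(m)}$ kills the identity of $C$ in the derived category of comodules. The same holds in $\mathcal D$, because $C$ lies in the thick subcategory described in (S1). So $p^{c(m)}$ kills the boundary map $\Sigma^{-1}C\to BP_*$, which proves Step 2.

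Finally, tensor the factorization of Step 2 with $T'_j$ and apply Step 1. ∎

**Proposition 4.3.** *For every $j$, the unit $u_j\in\pi^{0,0}T'_j$ is killed by $p^{k(m)}$.*

*Proof.* For $a\ge1$ put $c_a=p^{c(m)}\prod_{0<t<a}\epsilon(t)$. We show by induction on $a$ that $c_au_j\in\tau^a\pi^{a,a}T'_j$ for all $j$. The case $a=1$ follows from Lemma 4.2.

For the inductive step, write $c_au_{2j}=\tau^ay$, and let $y'$ be the image of $y$ in $\pi^{a,a}T'_j$. By Lemma 4.1, $\epsilon(a)y'$ is divisible by $\tau$. So $c_{a+1}u_j=\tau^a\epsilon(a)y'$ is divisible by $\tau^{a+1}$.

By Lemma 3.2 we conclude that $c_{2m}u_j=0$. Finally,
$$v_p(c_{2m})\le c(m)+2(m-1)+v_p\big((m-1)!\big)\le k(m).\qquad∎$$

### Proof of Theorem B

First let $Y$ be finite, connective and torsion-free. By (1), a class in $F^s\pi_nY$ lifts to some $x\in\pi^{s,n+s}\nu Y$. The hypothesis says that this bidegree has depth $n-(d-1)s<-\beta$. The cells of $\nu Y$ have depth $\ge0$. So by Lemma 3.2 the map
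$$\pi^{s,n+s}(T_j\otimes\nu Y)\to\pi^{s,n+s}(T'_j\otimes\nu Y)$$
is injective for every $j$. The image of $p^{k(m)}x$ on the right is $p^{k(m)}u_j\otimes x=0$. By Lemma 3.3, $p^{k(m)}x=0$.

Now let $L$ be a finite torsion-free spectrum of dimension at most $n$. Applying the case just proved to $\Sigma^nL^\vee$, where $L^\vee$ is the Spanier–Whitehead dual, gives the following.

**(U)** *If $n<(p^{m+1}-1)(s-2m)$, then every map $L\to S$ that lifts to $I^s$ is killed by $p^{k(m)}$.*

For a general connective $Y$, let $L$ be the $n$-skeleton of $I^s$, with its map $f:L\to S$. It is finite, and its cells all have the same parity. Every class in $F^s\pi_nY$ is in the image of $f\otimes Y$, and $p^{k(m)}f=0$ by (U). ∎

### Proof of Theorem A

Since $n<p^{m+1}-1$, Theorem B shows that $p^{k(m)}$ kills $F^{2m+1}\pi_nS$. We have $F^1\pi_nS=\pi_nS$. Each $F^s/F^{s+1}$ is a subquotient of $\operatorname{Ext}^{s,n+s}(BP_*,BP_*)$, so it is killed by $\epsilon(n+s)$.

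Therefore $\pi_nS/F^{2m+1}$ is killed by $\prod_u(\ell^u-1)$, where $u$ runs over $m$ consecutive positive integers less than $p^{m+1}$. Let $u_0$ be one of them with largest valuation. Then $v_p(u_0)\le m$, and $v_p(u)\le v_p(u-u_0)$ for $u\ne u_0$. So the product has valuation at most $2m+m+v_p((m-1)!)\le4m$. ∎

## 5. Effective nilpotence

Keep $m$, $d$ and $B$ as in §3.

**Lemma 5.1.** *There is a finite spectrum $X$ whose cells lie in even dimensions between $0$ and $p^{4m}$, which has a cell in dimension $0$, and whose mod $p$ cohomology is free over $B$.*

*Proof.* Let $r=p^m$ and $V=\widetilde H_*(\mathbb{CP}^r;\mathbb F_p)$. By Milnor's formula for the coaction, the matrix coefficients of $V$ generate $B_*$. So $\operatorname{Spec}B_*$ is a closed subgroup scheme of $SL(V)$. It lies in the $m$-th Frobenius kernel, since $p^m$-th powers vanish on the augmentation ideal of $B_*$.

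Let $\mathrm{St}$ be the Steinberg module of $GL(V)$ with highest weight $\lambda=(p^m-1)(r-1,\dots,1,0)$. Put $h=|\lambda|=(r-1)\binom r2$. We use four standard facts.

- $\mathrm{St}$ is the indecomposable tilting module of highest weight $\lambda$, and it is projective over the $m$-th Frobenius kernel of $SL(V)$ [Ja, II.10.2 and II.E]. It is therefore projective over every closed subgroup scheme of that kernel, and so is free over $B$.
- If $\lambda$ is a $p$-regular partition of $h$ with at most $r$ parts, then the tilting module of highest weight $\lambda$ is a summand of $V^{\otimes h}$ [BK]. Our $\lambda$ has distinct parts, so it is $p$-regular.
- The map $\mathbb F_p\Sigma_h\to\operatorname{End}_{GL(V)}(V^{\otimes h})$ is onto, where $GL(V)$ is the group scheme [DP].
- Idempotents of $\mathbb F_p\Sigma_h$ lift to $\mathbb Z_{(p)}\Sigma_h$, because $\mathbb Q$ is a splitting field for $\Sigma_h$ [CR, §30].

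So some idempotent of $\mathbb Z_{(p)}\Sigma_h$ splits off from $(\Sigma^\infty\mathbb{CP}^r)^{\otimes h}$ a spectrum with mod $p$ homology $\mathrm{St}$. Its cells lie in even dimensions between $0$ and $2rh\le r^4$. Desuspend it so that its bottom cell has dimension $0$. ∎

Fix such an $X$, with a minimal cell structure. Say that a finite spectrum $W$ has *size at most $\sigma$* if it has a filtration with at most $\sigma$ layers, where each layer has the form $X\otimes Z$ with $Z$ finite and has cells only in dimensions $[-\sigma,\sigma]$.

**Lemma 5.2.** *Suppose $S$ is a retract of a spectrum $W$ of size at most $\sigma$. Then $F^s\pi_nY=0$ for every connective $Y$, every $n\ge0$ and every $s\ge n/(d-1)+2\sigma$.*

*Proof.* We construct $ad$-connective spectra $X_a$ of finite type, with even cells and $B$-free cohomology, starting from $X_0=X$.

Given $X_a$, choose a $B$-basis of $H^*X_a$. Since $X_a$ has even cells, this basis is realized by a map $X_a\to M_a$ to a sum of even suspensions of $BP$. Let $X_{a+1}$ be the cofibre. The map $H^*M_a\to H^*X_a$ is a surjection of free $B$-modules, since $H^*BP=P$ is free over $B$. Its kernel $H^*X_{a+1}$ is therefore free and even. By (B2) it lies in degrees $\ge(a+1)d$.

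By evenness, the maps $\Sigma^{-1}X_{a+1}\to X_a$ become null after tensoring with $BP$. So for any $Z$, the spectra $\Sigma^{-a}X_a\otimes Z$ form a $BP$-Adams tower for $X\otimes Z$. There are thus maps of towers over $X\otimes Z$,
$$I^a\otimes X\otimes Z\to\Sigma^{-a}X_a\otimes Z\to I^a\otimes X\otimes Z .$$
Call the composite $\phi_a$, and write $\iota$ for the maps in the canonical tower.

We claim that $\iota\phi_a=\iota$ for $a\ge1$. This is clear for $a=1$. If it holds for $a$, then $\phi_a-1$ factors through a $BP$-module, so $\iota(\phi_{a+1}-1)=(\phi_a-1)\iota=0$.

Consequently, if $Z$ is $(-\sigma)$-connective, then
$$\pi_n(I^a\otimes X\otimes Z)\to\pi_n(I^{a-1}\otimes X\otimes Z)$$
is zero whenever $a(d-1)>n+\sigma$.

Let $a$ be the least integer satisfying this inequality. Each of the $\sigma$ maps leading from $\pi_n(I^{a+\sigma-1}\otimes W\otimes Y)$ to $\pi_n(I^{a-1}\otimes W\otimes Y)$ moves a class down one step in the filtration of $W$. So their composite is zero. Passing to the retract gives $F^{a+\sigma-1}\pi_nY=0$, and $a+\sigma-1\le n/(d-1)+2\sigma$. ∎

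**Lemma 5.3.** *Multiplication by $p^{k(4m+1)}$ on $S$ factors through a spectrum of size at most $(16m+4)p^{4m}$.*

*Proof.* Let $J$ be the fibre of the inclusion $S\to X$ of a bottom cell. It has odd cells, so $J\to S$ lifts to $I$. Put $M=4m+1$ and $s=4M$. The map $f:J^{\otimes s}\to S$ lifts to $I^s$, and its source has dimension at most
$$sp^{4m}<(p^{M+1}-1)(s-2M).$$
By (U), applied with $M$ in place of $m$, we have $p^{k(M)}f=0$. So multiplication by $p^{k(M)}$ extends over the cofibre of $f$. This cofibre has layers $X\otimes J^{\otimes a}$ for $0\le a<s$, with cells in dimensions $[-s,sp^{4m}]$. ∎

**Lemma 5.4.** *Let $v\ge1$. If multiplication by $p^v$ on $S$ factors through a spectrum $W$ of size at most $\sigma$, then multiplication by $p^{v-1}$ factors through a spectrum of size at most $p^3\sigma$.*

*Proof.* Put $a=p^v$, and apply the norm $N=N_e^{C_p}$ of [HHR] to $S\to W\to S$. The resulting self-map of the equivariant sphere has underlying degree $a^p$ and degree $a$ on geometric fixed points. In the Burnside ring it is therefore
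$$N(a)=a+\frac{a^p-a}{p}\,[C_p].$$

The tom Dieck splitting [LMS, V.11.1] gives $S^{C_p}\simeq S\oplus\Sigma^\infty_+BC_p$. Projecting to the second summand and collapsing $BC_p$ gives a map $S^{C_p}\to S$ that sends $1$ to $0$ and $[C_p]$ to $1$. So the composite
$$S\xrightarrow{1}S^{C_p}\to(NW)^{C_p}\to S^{C_p}\to S \tag{4}$$
is $(a^p-a)/p$, a unit multiple of $p^{v-1}$.

It remains to replace $(NW)^{C_p}$ by a spectrum of bounded size. Isotropy separation gives a cofibre sequence
$$D\to(NW)^{C_p}\to W,\qquad D=(W^{\otimes p})_{hC_p}.$$
Give $EC_p$ its standard cell structure, with one free cell in each dimension. Put $q=(p+1)\sigma$ and
$$D'=\big(W^{\otimes p}\otimes(EC_p^{(q)})_+\big)_{hC_p}.$$
The cofibre of $D'\to D$ has cells in dimensions $\ge q+1-p\sigma=\sigma+1$. So the attaching map $\Sigma^{-1}W\to D$ lifts to $D'$. Let $W'$ be the cofibre of the lift. The map $W'\to(NW)^{C_p}$ has cofibre $D/D'$, so (4) factors through $W'$.

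Filter $D'$ by the tensor product of the filtrations on the $p$ copies of $W$ and the skeletal filtration of $EC_p^{(q)}$. This filtration is equivariant. Because the cells of $EC_p$ are free, its $e$-th layer is
$$\bigoplus_{a_1+\dots+a_p+j=e}\Sigma^j\operatorname{gr}_{a_1}W\otimes\dots\otimes\operatorname{gr}_{a_p}W,\qquad 0\le a_i<\sigma,\quad 0\le j\le q .$$
There are at most $(2p+1)\sigma$ layers. Each has the form $X\otimes Z$, with cells in dimensions $[-p\sigma,(2p+1)\sigma]$. Adding the layers of $W$ shows that $W'$ has size at most $(2p+2)\sigma\le p^3\sigma$. ∎

### Proof of Theorem C

Put $M=4m+1$. By Lemma 5.3 and $k(M)$ applications of Lemma 5.4, $S$ is a retract of a spectrum of size at most
$$\sigma=(16m+4)\,p^{4m+3k(M)} .$$
Since $M\ge5$, we have $\log_p3M\le M-1$, and so $k(M)\le2M^2\le50m^2$. Also $2(16m+4)\le p^{6m}$. Hence $2\sigma\le p^{160m^2}$. Since $d-1\ge p^m$, Lemma 5.2 gives the first assertion.

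For $n\ge p^{161}$, take $m=\lfloor\sqrt{(\log_pn)/161}\rfloor$. Then $p^{160m^2}\le n/p^m$, so
$$g_p(n)<2n/p^m\le2p\cdot n\cdot p^{-\sqrt{\log_pn}/13}.\qquad∎$$

### Proof of Corollary D

Since $I$ is $(2p-3)$-connective, only primes with $2p-3\le n$ matter in either part.

(1) By Theorem A, each such prime contributes $O(\log^2n)$ to the logarithm of the exponent, uniformly in $p$. It remains to count the primes $p>n^{1/3}$ that contribute.

For odd $p$, the group $\operatorname{Ext}^{s,t}(BP_*,BP_*)$ vanishes unless $2p-2$ divides $t$ and $t\ge(s-1)p(p-1)$. These are the standard sparseness property and vanishing line [R1, §§4.4, 5.1]. So for a contributing prime $p>n^{1/3}$, the number $p-1$ divides $n+s$ for some $s=O(n^{1/3})$. Each such $n+s$ has $n^{o(1)}$ divisors. Hence at most $n^{1/3+o(1)}$ primes contribute.

(2) It suffices to show that $x^N=0$ after localizing at each prime. There $x\in F^1\pi_nA$, so $x^N\in F^N\pi_{Nn}A$. Let $m\ge1$ be least with $p^m\ge2n$. By Theorem C, $x^N=0$ once $N\ge2p^{160m^2}$. Since $p^m\le2np\le n(n+3)$,
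$$\log p^{m^2}=\frac{(\log p^m)^2}{\log p}=O\big(\log^2(n+2)\big)$$
uniformly in $p$. ∎

## References

- [Ba] W. Balderrama, *Kahn–Priddy theorems via the norm*, arXiv:2604.12679.
- [BK] J. Brundan and A. Kleshchev, *Modular Littlewood–Richardson coefficients*, Math. Z. 232 (1999).
- [Bu] R. Burklund, *How big are the stable homotopy groups of spheres?*, with an appendix joint with A. Senger, arXiv:2203.00670.
- [CR] C. Curtis and I. Reiner, *Methods of Representation Theory I*, Wiley, 1981.
- [DHS] E. Devinatz, M. Hopkins and J. Smith, *Nilpotence and stable homotopy theory I*, Ann. of Math. 128 (1988).
- [DP] C. De Concini and C. Procesi, *A characteristic free approach to invariant theory*, Adv. Math. 21 (1976).
- [HHR] M. Hill, M. Hopkins and D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).
- [Ho] M. Hopkins, *The mathematical work of Douglas C. Ravenel*, Homology Homotopy Appl. 10 (2008).
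- [HPS] M. Hopkins, J. Palmieri and J. Smith, *Vanishing lines in generalized Adams spectral sequences are generic*, Geom. Topol. 3 (1999).
- [Ja] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.
- [LMS] L. G. Lewis, J. P. May and M. Steinberger, *Equivariant Stable Homotopy Theory*, Lecture Notes in Math. 1213, 1986.
- [Ma1] A. Mathew, *Torsion exponents in stable homotopy and the Hurewicz homomorphism*, arXiv:1501.07561.
- [Ma2] A. Mathew, *Examples of descent up to nilpotence*, arXiv:1701.01528.
- [MNN] A. Mathew, N. Naumann and J. Noel, *On a nilpotence conjecture of J. P. May*, arXiv:1403.2023.
- [NR] H. Nakai and D. Ravenel, *The method of infinite descent in stable homotopy theory II*, arXiv preprint, 2018.
- [Ps] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023); arXiv:1803.01804.
- [R1] D. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS Chelsea, 2004.
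- [R2] D. Ravenel, *Nilpotence and Periodicity in Stable Homotopy Theory*, Ann. of Math. Studies 128, 1992.
- [Ri] J. Rickard, *Idempotent modules in the stable category*, J. London Math. Soc. 56 (1997).
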